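\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ot}{\tilde{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\title{High-precision determinants of planar and minor-free\\ diagonally dominant matrices in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the determinant of an $n\times n$ diagonally dominant matrix with a planar graph, to within a factor $1\pm\epsilon$, in time $n\log^{O(1)}(n\kappa/\epsilon)$, where $\kappa$ is the condition number. The matrix need not be symmetric and its signs are arbitrary. The same bound holds for graphs of bounded genus, and for graphs of bounded degree that exclude a fixed minor. The algorithm also returns the entries of the inverse on the diagonal and on the edges. The best previous bound, even for counting the spanning trees of a planar graph within a factor of two, was the $n^{\omega/2+o(1)}$ of nested dissection. The proof rests on an inequality for loop-erased walks in an arbitrary Markov chain: two blocks of a Schur complement that both have large numerical rank are carried by paths that seldom meet.
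\end{abstract}

\section{Introduction}

A real $n\times n$ matrix $A$ is \emph{diagonally dominant} (DD) if
\[
A_{ii}\geq\sum_{j\neq i}|A_{ij}|\qquad\text{for every }i,
\]
and it is SDD if it is also symmetric. Its graph $G(A)$ has an edge $ij$ whenever $i\ne j$ and $A_{ij}$ or $A_{ji}$ is non-zero. We write $m$ for the number of non-zero entries. An invertible DD matrix has a positive determinant, and the subject of this article is the cost of computing it.

Linear systems in these matrices can be solved in near-linear time, with only a polylogarithmic dependence on the precision and on the condition number. Hunter, El Alaoui and Bayen \cite{HEB} sought a counterpart for the determinant. They estimated $n^{-1}\log\det A$ for SDD matrices to within $\epsilon$ in time about $m\epsilon^{-2}$, which determines $\det A$ up to a factor $e^{\epsilon n}$. All later algorithms known to us that reach a constant factor take superlinear time, even when $G(A)$ is planar.

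We show that for planar graphs, and for several larger classes, the determinant is as cheap as a linear solve up to polylogarithmic factors, at every precision. We also show that the same guarantee for two stacked grids would count triangles in nearly quadratic time.

\subsection{Background}

Earlier work follows three approaches.

The first is \emph{sampling}. After \cite{HEB}, a factor $1\pm\epsilon$ for Laplacians was obtained in time $\Ot(n^2\epsilon^{-2})$ by Durfee, Peebles, Peng and Rao \cite{DPPR}, in time $m^{1+o(1)}+n^{15/8+o(1)}\epsilon^{-7/4}$ by Chu et al.\ \cite{Chu}, in time $\Ot(m^{3/2}/\epsilon)$ by Liu, Peng and Yang \cite{LPY}, and in time $\Ot(m+n^{3/2}/\epsilon)$ by Li and Yang \cite{LY}. These algorithms accept any graph, and their cost is polynomial in $1/\epsilon$.

The second is \emph{elimination}. Nested dissection \cite{LRT,AY} reduces a planar determinant to dense operations on matrices of order $O(\sqrt n)$, called fronts. It takes $n^{\omega/2+o(1)}$ operations, where $\omega$ is the exponent of matrix multiplication. The exponent $\omega/2$ is $3/2$ with classical multiplication and $9/8$ with the recently announced bound $\omega\le 9/4$ \cite{OAI}. To our knowledge this is the best bound for planar Laplacians, whether one wants the exact determinant or a constant factor. Exact counting of weighted planar matchings is in fact as hard as dense determinants \cite{CW}.

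The third is \emph{compression}. Fast direct solvers replace blocks of the fronts by matrices of low rank \cite{XCGL,Mar,HY}. The rank bounds that support this practice concern discretized elliptic equations, and their constants depend on the regularity of the mesh and on the contrast of the coefficients \cite{BH,SSO}. They do not apply to an arbitrary weighted graph.

Our algorithm is a compressed nested dissection. Each front is handled with a sparsifier and a power series for the logarithm, as in \cite{HEB}. The new ingredient is a rank bound that uses no geometry. Its starting point is Fomin's expression of minors through loop-erased walks \cite{Fom}. It plays the part that the Monge property plays for planar shortest paths \cite{FR}.

\subsection{Applications}

The likelihood of a Gaussian field contains the log-determinant of its precision matrix. The gradient of that term and the marginal variances are entries of the inverse on the edges and on the diagonal. Fields on two-dimensional domains are among the motivations of \cite{HEB}. The same quantities for a Laplacian are the number of spanning trees and the effective resistances. Non-symmetric matrices arise from Markov chains and from the counting of arborescences and Eulerian circuits.

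\subsection{A note on precision}

We bound the error on $\log\det A$ itself, without dividing by $n$, since this is what a count or a likelihood ratio requires. Norms are spectral norms. As in the solvers that we call, time is the number of arithmetic operations on real numbers. We account for all truncation and solver errors, but not for floating-point rounding. The notation $\Ot$ hides fixed powers of the logarithms of the size, the condition number, the inverse precision and the inverse failure probability.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that takes an invertible DD matrix $A$ of order $n$, a bound $\kappa$ on its condition number, and $\epsilon,\eta\in(0,1/2)$. With probability at least $1-\eta$, it returns
\begin{enumerate}
\item a number $z$ with $|z-\log\det A|\le\epsilon$, and
\item every entry $(A^{-1})_{ij}$ with $i=j$ or $ij$ an edge of $G(A)$, to within $\epsilon\|A^{-1}\|$.
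\end{enumerate}
If $G(A)$ is planar, the running time is
\[
n\log^{O(1)}\frac{n\kappa}{\epsilon\eta}.
\]
If $G(A)$ is given with an embedding in a surface of genus $g$, this bound is multiplied by $(g+1)^{O(1)}$. If $G(A)$ has maximum degree $\Delta$ and no $K_h$ minor, for a given $h$, it is multiplied instead by $(h\Delta)^{O(1)}$. All exponents are absolute constants.
\end{theorem}

\begin{corollary}
In a connected planar graph with weights in $[1,W]$, the weighted number of spanning trees and the effective resistances of all edges can be computed to within a factor $1\pm\epsilon$, with high probability, in time $n\log^{O(1)}(nW/\epsilon)$. The same holds, with $W=1$, for the number of Eulerian circuits of a connected simple planar Eulerian digraph.
\end{corollary}
\begin{proof}
Delete one row and the matching column of the Laplacian. The result is DD. Its symmetric part is a grounded Laplacian of a connected graph with weights at least $1/2$, so its condition number is $(nW)^{O(1)}$. The counts follow from the matrix-tree and BEST theorems. The resistance of an edge $ij$ is $(A^{-1})_{ii}+(A^{-1})_{jj}-2(A^{-1})_{ij}$, with zero entries for the deleted vertex, and it is at least $1/(nW)$.
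\end{proof}

Section \ref{sec:rank} proves the inequality on loop-erased walks, which holds in any graph. As a by-product, every totally nonnegative matrix admits a fast approximate matrix-vector product (Corollary \ref{cor:tn}). Section \ref{sec:nd} applies the inequality to minor-free graphs and proves Theorem \ref{thm:main}. Section \ref{sec:hard} explains why small separators alone are unlikely to suffice. The auxiliary lemmas are proved in the appendices.

\section{Numerical rank and loop-erased walks}\label{sec:rank}

We write $M[X,Y]$ for a submatrix, $M[X]$ for $M[X,X]$, and $\sigma_j(M)$ for the $j$-th largest singular value, which is zero beyond the dimensions of $M$.

Consider a finite set split into $s$ \emph{terminals} $B$ and \emph{inner vertices} $C$. Let $P$ be a real matrix indexed by $B\cup C$, and let $Q_{uv}=|P_{uv}|$. Assume that the rows of $Q$ have sums at most $1$, and that $Q[C]$ has spectral radius less than $1$. We study the matrix
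\[
H=P[B]+P[B,C]\,(I-P[C])^{-1}P[C,B].
\]
The associated \emph{walk} moves from $u$ to $v$ with probability $Q_{uv}$ and is killed with the remaining probability. It stops at the first positive time at which it is in $B$. Its law from $v$ is $\mathbb{P}_v$. We write $\tau_W$ for the time of its first visit to a set $W$, with $\tau_W=\infty$ if there is none.

Fix disjoint sets $X,Y\subseteq B$. An \emph{$(X,Y)$-path} is a self-avoiding path from $X$ to $Y$ whose other vertices are inner and whose steps have positive probability. A \emph{$j$-system} is a set $\Gamma$ of $j$ vertex-disjoint $(X,Y)$-paths. We call $\Gamma^\circ$ its set of inner vertices, and we define
\[
w(\Gamma)=\frac{\det(I-Q[C\setminus\Gamma^\circ])}{\det(I-Q[C])}\prod_{\text{steps }uv\text{ of }\Gamma}Q_{uv},
\qquad
Z_j=\sum_{j\text{-systems }\Gamma}w(\Gamma).
\]
In particular $Z_0=1$. The next lemma is a form of known identities for loop-erased walks \cite{Fom,LL}. A proof is in Appendix A.

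\begin{lemma}\label{lem:fomin}
(a) Let $\gamma$ be an $(X,Y)$-path that starts at $x$ and is disjoint from a system $\Gamma$. Then
\[
w(\Gamma\cup\{\gamma\})=w(\Gamma)\;\mathbb{P}_x\big[\text{the walk avoids }\Gamma^\circ\text{ and its loop erasure is }\gamma\big].
\]
(b) For every $j$, we have $\prod_{i\le j}\sigma_i(H[X,Y])\le Z_j\le s^j$.
\end{lemma}

Given an integer $k\ge1$ and $\delta\in(0,1)$, call the pair $(X,Y)$ \emph{heavy} if $\sigma_{2k}(H[X,Y])\ge\delta$. Large rank alone implies that $X$ and $Y$ are joined by many disjoint paths, but the paths of two different pairs could still cross each other like the rows and columns of a grid. Large numerical rank excludes this.

\begin{theorem}\label{thm:cross}
Let $\lambda=\lceil 2\log_2(s/\delta)\rceil$. One can attach to each heavy pair $(X,Y)$ a probability distribution on $(X,Y)$-paths with the following property. Two paths drawn independently, for any two heavy pairs, share an inner vertex with probability at most $(2\lambda+4)/k$.
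\end{theorem}

\begin{proof}
For a heavy pair, Lemma \ref{lem:fomin}(b) gives $Z_{2k}\ge\delta^{2k}$ and $Z_k\le s^k$. Hence some $j$ with $k<j\le2k$ satisfies
\begin{equation}\label{eq:ratio}
Z_j/Z_{j-1}\ge\delta^2/s.
\end{equation}
Fix such a $j$. To draw a path, first draw a $j$-system $\Gamma$ with probability $w(\Gamma)/Z_j$, and then take one of its paths uniformly. Let $\Gamma'$, of size $j'$, be the system drawn independently for a second heavy pair. We bound the expected number of pairs $(\gamma,\gamma')\in\Gamma\times\Gamma'$ that share an inner vertex.

For each such pair choose a shared inner vertex $v$, and put $W=(\Gamma\setminus\{\gamma\})^\circ$ and $W'=(\Gamma'\setminus\{\gamma'\})^\circ$. Since the two events are disjoint,
\[
\mathbb{P}_v[\tau_{W'}<\tau_W]+\mathbb{P}_v[\tau_W<\tau_{W'}]\le1.
\]
Charge the pair to $\gamma$ if the first term is at most $1/2$. Otherwise the second term is at most $1/2$, and we charge the pair to $\gamma'$.

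We now bound the charges received by $\Gamma$. Fix $\Gamma'$ and a $(j-1)$-system $\Gamma_0$ for the first pair, and let $W=\Gamma_0^\circ$. Call an inner vertex $v$ of a path $\gamma'\in\Gamma'$ \emph{risky} if
\[
\mathbb{P}_v\big[\tau_{(\Gamma'\setminus\{\gamma'\})^\circ}<\tau_W\big]\le1/2.
\]
This notion depends only on $\Gamma_0$ and $\Gamma'$. Suppose that $\Gamma=\Gamma_0\cup\{\gamma\}$ and that $\gamma$ receives more than $r$ charges. Then $\gamma$ contains risky vertices of $r+1$ different paths of $\Gamma'$, and so does every walk whose loop erasure is $\gamma$.

Run the walk from any $x\in X$. Let $t_1<t_2<\cdots$ be the successive times at which it stands on a risky vertex of a path of $\Gamma'$ on which it has not visited a risky vertex before. These are stopping times, taken to be infinite when they do not exist. If $t_{i+1}<\tau_W$, then after time $t_i$ the walk reaches an inner vertex of another path of $\Gamma'$ strictly before it reaches $W$. By the strong Markov property,
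\[
\mathbb{P}_x[t_{i+1}<\tau_W]\le\tfrac12\,\mathbb{P}_x[t_i<\tau_W],
\qquad\text{and so}\qquad
\mathbb{P}_x[t_{r+1}<\tau_W]\le2^{-r}.
\]
Apply Lemma \ref{lem:fomin}(a) and then \eqref{eq:ratio}. For every $\Gamma'$, the expected number of paths of $\Gamma$ with more than $r$ charges is at most
\[
\frac1{Z_j}\sum_{\Gamma_0}w(\Gamma_0)\sum_{x\in X}2^{-r}\le\frac{sZ_{j-1}}{Z_j}\,2^{-r}\le2^{\lambda-r}.
\]
The expected total charge of $\Gamma$ is therefore at most $\sum_{r\ge0}\min(j,2^{\lambda-r})\le j\lambda+2$. By the same argument, that of $\Gamma'$ is at most $j'\lambda+2$. The two chosen paths thus meet with probability at most $((j+j')\lambda+4)/(jj')\le(2\lambda+4)/k$.
\end{proof}

We will use Theorem \ref{thm:cross} to establish the following property. It does not say where the blocks of large rank are, since their position depends on the weights.

\begin{definition}
A square matrix with ordered indices is \emph{$(k,\delta,D)$-compressible} if, for every $t$ and every partition of the indices into $t$ intervals, at most $Dt$ of the $t^2$ resulting blocks have $\sigma_{2k}\ge\delta$.
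\end{definition}

\begin{lemma}\label{lem:compress}
Let $S$ be $(k,\delta,D)$-compressible of order $s$, with $D\ge1$. Suppose that we are given a matrix $\tilde S$ with $\|\tilde S-S\|\le\delta$. In time $\Ot(ks^2)$, and with probability at least $1-\eta$, one can compute the entries of a matrix $\hat S$ with $\|\hat S-S\|\le7s^{3/2}\delta$, and a representation that multiplies a vector by $\hat S$ or $\hat S^T$ in time $O(Dks\log 2s)$.
\end{lemma}

The proof, in Appendix A, splits blocks into four until they have low rank. Before turning to determinants, we give the simplest use of these two results. A matrix is totally nonnegative if all its minors are nonnegative.

\begin{corollary}\label{cor:tn}
Let $N$ be a totally nonnegative matrix of order $s\ge2$ with entries at most $1$, and let $\epsilon\in(0,1)$. In time $\Ot(s^2)$, with high probability, one can build a matrix within $\epsilon$ of $N$ that multiplies a vector in time $O(s\log s\log(s/\epsilon))$.
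\end{corollary}
\begin{proof}
By \cite{Bre}, there is an acyclic network with weights $a_{uv}\ge0$ such that $N_{ij}$ is the total weight of the paths from source $i$ to sink $j'$. It is embedded in a disc, with $1,\dots,s,s',\dots,1'$ in this order on the boundary. Let $f(v)$ be the total weight of the paths from $v$ to the sinks, so that $f=1$ at the sinks and $f\le s$ at the sources. Put $P_{uv}=a_{uv}f(v)/f(u)$, or $0$ if $f(u)=0$, and take the $2s$ sources and sinks as terminals. Then $N_{ij}=f(i)H_{ij'}$.

Take $\delta=\epsilon/(7s^{5/2})$ and $k=2\lambda+5$. A block of $N$ with $\sigma_{2k}\ge s\delta$ comes from a heavy pair. If one such block lay strictly above and strictly to the right of another, every path of the first would meet every path of the second, contrary to Theorem \ref{thm:cross}. These blocks therefore form a monotone chain, and there are at most $2t-1$ of them. So $N$ is $(k,s\delta,2)$-compressible, and Lemma \ref{lem:compress} applies.
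\end{proof}

\section{Nested dissection with compressed fronts}\label{sec:nd}

\subsection{Two reductions}

For $\mu\in(0,1]$, call $M$ \emph{$\mu$-dominant} if both $M-\mu I$ and its transpose are DD. Then $x^TMx\ge\mu\|x\|^2$ and $\|M^{-1}\|\le1/\mu$. Call $M$ \emph{normalized} if the absolute values in each row and in each column sum to at most $1$. Then $\|M\|\le1$.

If $M$ has both properties, so do its principal submatrices and Schur complements. Indeed, eliminating a pivot $p$ removes the entry $M_{ip}$ from row $i$ and changes the rest of that row by at most $|M_{ip}|$ in $\ell_1$ norm. The same holds for columns.

\begin{lemma}\label{lem:scale}
In time $\Ot(m)$, the task of Theorem \ref{thm:main} reduces to the same task for a normalized $\mu$-dominant matrix with the same graph. Both $\mu$ and the new precision are at least $(\epsilon/(n\kappa))^{O(1)}$.
\end{lemma}

The second reduction replaces vertices by trees of very large conductance.

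\begin{lemma}\label{lem:expand}
Let $A$ be an invertible DD matrix with largest diagonal entry $1$ and condition number at most $\kappa$. Let $G'$ be a graph whose $n'$ vertices are partitioned into given trees $T_1,\dots,T_n$, with an edge between $T_i$ and $T_j$ for each edge $ij$ of $G(A)$. Let $\Lambda=(n'\kappa/\epsilon)^c$ for a large constant $c$. In linear time one can build a DD matrix $A'$, with $G(A')\subseteq G'$ and condition number $\Lambda^{O(1)}$, such that
\[
\big|\log\det A'-(n'-n)\log\Lambda-\log\det A\big|\le\epsilon,
\qquad
\big|(A'^{-1})_{uv}-(A^{-1})_{ij}\big|\le\epsilon
\]
for all $u\in T_i$ and $v\in T_j$. If $A$ is symmetric, so is $A'$.
\end{lemma}

Both lemmas are proved in Appendix B. Suppose that $G(A)$ is embedded in a surface of genus $g$; in the planar case an embedding can be found in linear time. Replace each non-isolated vertex by a path with one vertex for each incident edge, in the order of the embedding. The new graph has $O(n+g)$ vertices and maximum degree $3$. It lies on the same surface, so it has no $K_h$ minor for some $h=O(\sqrt{g+1})$. By Lemma \ref{lem:expand}, only the last running time in Theorem \ref{thm:main} needs a proof.

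Connected components can be treated separately. From now until Section \ref{sec:hard}, $A$ is therefore normalized and $\mu$-dominant. Its graph $G=(V,E)$ is connected, with $n\ge2$ vertices, maximum degree $\Delta$ and no $K_h$ minor. The notation $\Ot$ also hides fixed powers of $h$, $\Delta$ and $\log(1/\mu)$.

\subsection{A dissection into connected sets}

For $U\subseteq V$, let $\partial U$ be the set of vertices of $U$ with a neighbor outside $U$.

\begin{lemma}\label{lem:tree}
In time $\Ot(n)$ one can split $V$ recursively in two, down to single vertices, and find a spanning tree $T$ of $G$, with the following properties. The recursion has depth $d=O(\Delta\log n)$. At most $d$ edges of $T$ leave any set $U$ of the recursion. Finally, $\sum_U|\partial U|^2=\Ot(n)$.
\end{lemma}

\begin{proof}
We use the separator algorithm of \cite{BKLLM}. In a $K_h$-minor-free graph with $r$ vertices, it takes time $h^{O(1)}r$ and finds $h^{O(1)}\sqrt r$ vertices whose removal leaves components of size at most $2r/3$.

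We first split a connected set $U$, with $|U|\ge2$, into two connected sets. Maintain a partition of $U$ into connected parts, namely a \emph{core} and some \emph{branches}. Each branch is adjacent to the core and has at most $|U|/2$ vertices. Every edge between different parts has a marked endpoint. At the start the core is $U$.

While the core has more than one vertex, compute a separator of the core and mark it. Break the core into pieces: the single vertices of the separator and the remaining components. Join the pieces into a tree using edges of $G$, and attach each branch as a leaf to an adjacent piece. Weigh the nodes of this tree by their numbers of vertices. Starting at any piece, move towards a subtree of weight greater than $|U|/2$ as long as there is one. This search ends, and it never enters a branch. Its last piece becomes the core, and the subtrees around that piece become the branches.

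The cores shrink geometrically, so there are $O(\log n)$ rounds and $h^{O(1)}\sqrt{|U|}$ marked vertices. The last core is one vertex, with at most $\Delta$ branches. The largest branch $U_1$ has between $|U|/(2\Delta)$ and $|U|/2$ vertices, and $U_2=U\setminus U_1$ is connected. The number of edges between $U_1$ and $U_2$ is $c_U\le\Delta h^{O(1)}\sqrt{|U|}$.

Recursion gives the stated depth and time. To form $T$, choose one edge between the two sides of each split. An edge of $T$ that leaves $U$ was chosen at a proper ancestor of $U$, so there are at most $d$ of them.

For a proper ancestor $W$ of $U$, let $c_W(U)\le c_W$ count the edges cut at $W$ that have an endpoint in $U$. Then $|\partial U|\le\sum_Wc_W(U)$, and $\sum_Uc_W(U)\le2d\,c_W$. By the Cauchy--Schwarz inequality,
\[
\sum_U|\partial U|^2\le d\sum_U\sum_Wc_W(U)^2\le2d^2\sum_Wc_W^2=\Ot(n).\qedhere
\]
\end{proof}

\subsection{Schur complements are compressible}

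Let $U\ne V$ be a set of the recursion, and let $S_U$ be the Schur complement of $A[U]$ onto $\partial U$. We order its indices as follows. Fix an Euler tour of $T$, that is, a closed walk that uses each edge once in each direction. For each $u\in\partial U$, choose a neighbor $o(u)\notin U$. The \emph{time} of $u$ is that of the first visit of the tour to $o(u)$. Sort $\partial U$ by time, breaking ties arbitrarily.

\begin{theorem}\label{thm:schur}
There is a constant $c$ such that, for every $\delta\in(0,1)$ and every integer $k\ge ch^4\log^5(n/\delta)$, the matrix $S_U$ is $(k,\delta,D)$-compressible with $D=O(d+\Delta^2h^2\log^3n)$.
\end{theorem}

The idea is that too many heavy blocks would give a clique minor. Random paths that rarely collide have been used to build minors before, for instance in \cite{BKLLM}. We need a minor made of few paths, in the manner of Shapira and Sudakov \cite{SS}. The following version is proved in Appendix B.

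\begin{lemma}\label{lem:small}
There are $D_0=O(h^2\log^3n)$ and $L_0=O(h^2\log^2n)$ with the following property. For $1\le t\le n$, every simple graph with at most $t$ vertices and at least $D_0t$ edges contains a subdivision of $K_h$ with at most $L_0$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:schur}]
Let $R$ be the diagonal part of $A[U]$. Apply Section \ref{sec:rank} with $P=I-R^{-1}A[U]$, $B=\partial U$ and $C=U\setminus\partial U$. The rows of $Q$ have sums less than $1$, and $S_U=R[B](I-H)$. Partition $B$ into intervals $B_1,\dots,B_t$. Since $\|R\|\le1$, a block $S_U[B_a,B_b]$ with $a\ne b$ and $\sigma_{2k}\ge\delta$ comes from a heavy pair $(B_a,B_b)$.

For each $a$, consider the stretch of the tour from the earliest to the latest time of an element of $B_a$. The vertices it visits form a subtree $T_a$ of $T$, which contains $o(u)$ for all $u\in B_a$. Hence $B_a\cup T_a$ is connected in $G$. We need two facts about these subtrees.

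First, \emph{at most $d$ of them meet $U$}. Each stretch starts outside $U$, different stretches share no step, and the tour enters $U$ at most $d$ times.

Second, \emph{they can be ordered so that each meets at most $2\Delta$ earlier ones}. A time that belongs to two stretches is an endpoint of both, so it is the time of an element in each of the two intervals. The first visit to a vertex therefore lies in at most $\Delta$ stretches. Each of its other visits, of which there are at most $\Delta$, lies in at most one. So each vertex lies in at most $2\Delta$ subtrees. Root $T$ and order the subtrees by the depth of their top vertex. A subtree that meets a later one contains the top vertex of the later one, and the fact follows.

Set aside the pairs $(a,b)$ for which $a=b$, or $T_a\cup T_b$ meets $U$, or $T_a$ meets $T_b$. There are at most $(1+2d+4\Delta)t$ of them. Suppose for a contradiction that more than $256\Delta^2D_0t$ heavy pairs remain. They give more than $128\Delta^2D_0t$ unordered pairs.

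Select each index independently with probability $1/(8\Delta)$. Keep a selected index $a$ if no earlier subtree that meets $T_a$ is selected. The subtrees that are kept are pairwise disjoint. For each remaining pair, both indices are kept with probability at least
\[
(8\Delta)^{-2}\Big(1-\frac{4\Delta}{8\Delta}\Big)=\frac1{128\Delta^2}.
\]
In some outcome, the surviving pairs therefore form a graph with at least $D_0t$ edges. By Lemma \ref{lem:small}, it contains a subdivision of $K_h$ with at most $L_0$ edges.

For each edge of this subdivision, draw a path independently according to Theorem \ref{thm:cross}. Some two of these paths share an inner vertex with probability at most $L_0^2(\lambda+2)/k$, which is less than $1$ when $c$ is large. So there is a choice of paths with pairwise disjoint interiors. They are paths of $G$, and their interiors lie in $C$. The sets $B_a\cup T_a$ that they join are connected, pairwise disjoint, and disjoint from $C$. Contracting these sets exhibits a $K_h$ minor in $G$, a contradiction.
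\end{proof}

\subsection{Sparsifiers as preconditioners for the fronts}

A dense dominant matrix with a fast product can be inverted in nearly quadratic time, by preconditioning with a sparsifier. Its determinant then comes from the series for the logarithm, as in \cite{HEB}. A front is small enough that we can evaluate each trace on all the basis vectors, so there is no sampling error.

\begin{lemma}\label{lem:front}
Let $M$ be $\mu$-dominant of order $s$, with $\|M\|\le2$. Suppose that its entries are known and that it multiplies a vector in time $\tau\ge s$. Let $\nu\in(0,1/2)$. After $\Ot(s^2)$ preprocessing, each of the following can be done with probability at least $1-\eta$:
\begin{enumerate}
\item given $b$, compute $M^{-1}b$ to within $\nu\|b\|$, in time $\Ot(\tau)$;
\item compute $\log\det M$ to within $\nu$, in time $\Ot(s\tau)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix B.

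\subsection{The main algorithm}

We first recall the exact identities of nested dissection. Let $U$ have children $U_1$ and $U_2$. Put $F_U=\partial U_1\cup\partial U_2$, which contains $\partial U$, and $X_U=F_U\setminus\partial U$. The front at $U$ is the Schur complement of $A[U]$ onto $F_U$:
\begin{equation}\label{eq:front}
M_U=\begin{pmatrix}S_{U_1}&A[\partial U_1,\partial U_2]\\ A[\partial U_2,\partial U_1]&S_{U_2}\end{pmatrix}.
\end{equation}
It is normalized and $\mu$-dominant. At a leaf $S_{\{u\}}=A_{uu}$, and at the root $\partial V$ is empty. Writing $M=M_U$, $X=X_U$ and $B=\partial U$, we have
\begin{equation}\label{eq:up}
S_U=M[B]-M[B,X]\,M[X]^{-1}M[X,B].
\end{equation}
Every vertex is eliminated exactly once, so $\log\det A=\sum_U\log\det M_U[X_U]$.

The Schur complement of the whole of $A$ onto $F_U$ differs from $M$ only in its $B\times B$ block, and its inverse is $A^{-1}[F_U]$. Block inversion then gives the usual recurrence for selected entries of the inverse \cite{ET}:
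\begin{equation}\label{eq:down}
A^{-1}[F_U]=\begin{pmatrix}M[X]^{-1}&0\\0&0\end{pmatrix}
+\begin{pmatrix}-M[X]^{-1}M[X,B]\\ I\end{pmatrix}A^{-1}[B]\begin{pmatrix}-M[B,X]M[X]^{-1}&I\end{pmatrix}.
\end{equation}

\begin{quote}
\textbf{Algorithm CompressedLogDet}$(A,\epsilon,\eta)$
\begin{enumerate}
\item Build the recursion and the tree $T$ of Lemma \ref{lem:tree}, and sort each $\partial U$.
\item For each non-leaf $U$, from the bottom up:
\begin{enumerate}
\item Compress the computed $S_{U_1}$ and $S_{U_2}$ by Lemma \ref{lem:compress}, and assemble an approximate front $\hat M_U$ by \eqref{eq:front}.
\item Use Lemma \ref{lem:front} on $\hat M_U[X_U]$ to estimate its log-determinant $z_U$ and to evaluate \eqref{eq:up} one column at a time.
\end{enumerate}
\item For each non-leaf $U$, from the top down, evaluate \eqref{eq:down} with $\hat M_U$. Apply the left factor one column at a time and the right factor one row at a time.
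\item Return $\sum_Uz_U$ and the computed entries of the inverse.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho=(n/\mu)^{c'}$ for a large constant $c'$, and put $\delta_i=\epsilon\rho^{\,i-2d-2}$ for $0\le i\le d$. Take the least $k$ allowed by Theorem \ref{thm:schur} for $\delta=\delta_0$; it is then valid for every $\delta_i$. Use $\nu=\delta_0$ in Lemma \ref{lem:front}. The quantities $\log(1/\delta_0)$, $k$ and $D$ are all $\Ot(1)$. Divide $\eta$ among the randomized calls, and assume that they all succeed.

\emph{The determinant.} We show by induction that a set $U$ of height $i$ receives an approximation of $S_U$ with error at most $\delta_i$. Leaves are exact. For $i\ge1$, apply Lemma \ref{lem:compress} to the children with $\delta=\delta_{i-1}$, as Theorem \ref{thm:schur} permits. This gives
\[
\|\hat M_U-M_U\|\le\theta:=7n^{3/2}\delta_{i-1}\le\frac{\mu}{2\sqrt n}.
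\]
Hence $\hat M_U$ is $(\mu/2)$-dominant and has norm at most $2$. The same is true of $\hat M_U[X_U]$ and of its transpose, so Lemma \ref{lem:front} applies to both. The inverses of $\hat M_U[X_U]$ and $M_U[X_U]$ differ by at most $2\theta/\mu^2$, and their log-determinants differ by $O(n\theta/\mu)$. Including the errors of the solves, both $S_U$ and $\log\det M_U[X_U]$ are obtained with error $O(n\theta/\mu^2)\le\delta_i$. This completes the induction. The error on $\log\det A$ is at most $n\delta_d\le\epsilon$.

\emph{The inverse.} The block $A^{-1}[\partial U]$ is part of the matrix computed at the parent of $U$, and it is empty at the root. Suppose that it is known with error $e\le1$. Every factor in \eqref{eq:down} has norm $O(1/\mu)$, so the estimates above give $A^{-1}[F_U]$ with error at most $\rho(e+\delta_d)$. After $d<n$ levels the error is at most $d\rho^d\delta_d\le\epsilon$, and $\|A^{-1}\|\ge1$. Both endpoints of an edge belong to $F_U$ at the set $U$ where that edge is cut. All the required entries are therefore computed.

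\emph{The time.} Compression at $U$ costs $\Ot(|F_U|^2)$. The off-diagonal blocks of \eqref{eq:front} have at most $\Delta|F_U|$ non-zero entries. So $\hat M_U$, its transpose and their submatrices multiply a vector in time $\Ot(|F_U|)$. Steps 2 and 3 use one log-determinant and $O(|F_U|)$ solves and products, for a cost of $\Ot(|F_U|^2)$. By Lemma \ref{lem:tree}, these costs sum to $\Ot(n)$.
\end{proof}

\subsection{Small separators are not enough}\label{sec:hard}

The $r\times r\times2$ grid has separators of size $O(\sqrt n)$, so nested dissection treats it in time $n^{\omega/2+o(1)}$, just as it treats a planar graph. The next result shows that a smaller exponent for this grid, at high precision, would count triangles faster than matrix multiplication. The link between triangles and determinants of dense matrices is due to Musco et al.\ \cite{MNSUW}.

\begin{proposition}
Let $\alpha\ge1$. Suppose that $\log\det A$ can be computed to within $\epsilon$ in time $n^\alpha\log^{O(1)}(n\kappa/\epsilon)$ for SDD matrices whose graph is a subgraph of maximum degree $3$ of an $r\times r\times2$ grid. Then the triangles of any graph with $r$ vertices can be counted in time $\Ot(r^{2\alpha})$.
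\end{proposition}
\begin{proof}
Let the graph have $r\ge2$ vertices, $e$ edges, $q$ triangles and adjacency matrix $N$. Put $x=r^{-5}$ and $A=I-xN$. This matrix is SDD, with condition number at most $2$. Since $|\Tr N^j|\le r^j$,
\[
\big|\log\det A+x^2e+2x^3q\big|\le\sum_{j\ge4}\frac{(xr)^j}{j}\le\frac{x^3}4.
\]
An estimate of $\log\det A$ to within $x^3/4$ therefore determines $q$.

Let $G'$ consist of the rows of the first layer of the grid, the columns of the second layer, and the edges between the layers. Let $T_i$ be row $i$ and column $i$, joined at position $(i,i)$. The edge at position $(i,j)$ joins $T_i$ to $T_j$. Apply Lemma \ref{lem:expand}, and then the assumed algorithm with $n=2r^2$, each with $\epsilon=x^3/8$.
\end{proof}

\section*{Comments}

We do not decide whether a \emph{constant} factor can be reached in near-linear time on every graph. The proposition above concerns inverse polynomial precision only.

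For minor-free graphs of unbounded genus, our bound depends on the maximum degree. Theorem \ref{thm:cross} does not. The degree enters only through the dissection and the ordering of the boundaries, and it would be interesting to remove it.

The power of the logarithm is large, mostly because our analysis lets errors grow by a polynomial factor at each level. We have not tried to optimize it, and we make no claim about practical performance.

\section*{Appendix A: Proofs of Section \ref{sec:rank}}

\begin{proof}[Proof of Lemma \ref{lem:fomin}]
For $v\in C'\subseteq C$, let $g_{C'}(v)$ be the total $Q$-weight of the closed walks at $v$ that stay in $C'$, including the walk of length zero. By Cramer's rule,
\begin{equation}\label{eq:cramer}
g_{C'}(v)=\big((I-Q[C'])^{-1}\big)_{vv}=\frac{\det(I-Q[C'\setminus\{v\}])}{\det(I-Q[C'])}.
\end{equation}

(a) Let $\gamma=(x,v_1,\dots,v_r,y)$. Take a walk that avoids $\Gamma^\circ$ and has loop erasure $\gamma$, and cut it at its last visits to $v_1,\dots,v_r$. This is a bijection with the choices, for each $i$, of a closed walk at $v_i$ in $C_i=C\setminus(\Gamma^\circ\cup\{v_1,\dots,v_{i-1}\})$. The probability in the statement is thus the product of the step weights of $\gamma$ and of the numbers $g_{C_i}(v_i)$. The latter product telescopes by \eqref{eq:cramer}, which gives (a).

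(b) Summing (a) over $\Gamma$, $x$ and $\gamma$ gives $Z_j\le sZ_{j-1}$, hence $Z_j\le s^j$. Now take $X'\subseteq X$ and $Y'\subseteq Y$ of size $j$. Then
\[
\det\begin{pmatrix}I-P[C]&-P[C,Y']\\ P[X',C]&P[X',Y']\end{pmatrix}=\det(I-P[C])\,\det H[X',Y'].
\]
A bijection from the rows $C\cup X'$ to the columns $C\cup Y'$ consists of $j$ disjoint paths from $X'$ to $Y'$ and a permutation of the other inner vertices. Grouping the terms of the determinant by their paths gives
\[
\det H[X',Y']=\sum_{\Gamma:X'\to Y'}\pm\frac{\det(I-P[C\setminus\Gamma^\circ])}{\det(I-P[C])}\prod_{\text{steps }uv\text{ of }\Gamma}P_{uv}.
\]
Identity \eqref{eq:cramer} also holds for $P$. Each ratio above is therefore a product of sums over closed walks with weights $P$. Each such sum is bounded in absolute value by the same sum with weights $Q$. So the term of $\Gamma$ has absolute value at most $w(\Gamma)$, and the absolute values of all $j\times j$ minors of $H[X,Y]$ sum to at most $Z_j$. The product of the $j$ largest singular values is the norm of the matrix of these minors, so it is at most $Z_j$.
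\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compress}]
Halve the index set repeatedly. Level $\ell$ has $2^\ell$ intervals, of size $\lfloor s/2^\ell\rfloor$ or $\lceil s/2^\ell\rceil$. Starting from the whole of $\tilde S$, treat a block $N$ of level $\ell$ as follows. If $s/2^\ell<8k$, store it exactly. Otherwise draw a Gaussian matrix $\Omega$ with $4k+1$ columns, project the columns of $N$ onto the range of $N\Omega$, and compute the error in Frobenius norm. If the error is at most $6\sqrt s\,\delta$, store the projection in factored form. If $\lceil\log_2(2s^2/\eta)\rceil$ trials all fail, treat the four sub-blocks of $N$.

By \cite[Theorem 10.5]{HMT}, the expected error of a trial is at most $(2\sum_{i>2k}\sigma_i(N)^2)^{1/2}$. If the corresponding block of $S$ has $\sigma_{2k}<\delta$, then $\sigma_{2k}(N)<2\delta$. The expected error is then below $3\sqrt s\,\delta$, and a trial succeeds with probability at least $1/2$. There are at most $2s^2$ blocks in all. So, with probability at least $1-\eta$, at most $D2^\ell$ blocks are split at each level $\ell$.

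In that case level $\ell$ stores $O(D2^\ell)$ blocks, each with $O(ks/2^\ell)$ numbers, which gives the time for a product. The trials at one level cost $\Ot(ks^2)$. At most $s^2$ blocks are stored, so $\|\hat S-\tilde S\|\le6s^{3/2}\delta$.
\end{proof}

\section*{Appendix B: Proofs of Section \ref{sec:nd}}

We use two published algorithms. Each succeeds with probability at least $1-\eta$.

\medskip\noindent\textbf{Solver} (\cite[Theorem 2]{AJSS}, with the Eulerian solver of \cite{CKK}). Let $N$ be invertible, with $m$ non-zero entries and no positive off-diagonal entry, and let $N$ or $N^T$ be DD. Given $b$ and a bound $\kappa$ on the condition number, one can find $x$ with $\|Nx-b\|\le\nu\|b\|$ in time $m\log^{O(1)}(m\kappa/(\nu\eta))$.

\medskip\noindent\textbf{Sparsifier} (\cite[Section 3]{CKP}). An Eulerian Laplacian is a matrix with no positive off-diagonal entry whose rows and columns sum to zero. Given such a matrix $L$ of order $s$, one can find in time $\Ot(s^2)$ an Eulerian Laplacian $\tilde L$ with $\Ot(s)$ non-zero entries such that
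\[
|x^T(L-\tilde L)y|\le\tfrac18\sqrt{(x^TLx)(y^TLy)}\qquad\text{for all }x,y.
\]
Here $\Ot$ also hides powers of the logarithm of the ratio between the extreme weights.

\begin{proof}[Proof of Lemma \ref{lem:scale}]
Scale $A$ so that its largest diagonal entry is $1$. Then $1/(2\sqrt n)\le\|A^{-1}\|\le\kappa$. Put $\xi=\epsilon/(8n\kappa)$ and $A_1=A+\xi I$. This changes the log-determinant by at most $\epsilon/4$ and the inverse by at most $\epsilon\|A^{-1}\|/4$.

Let $N$ be $A_1$ with each off-diagonal entry replaced by minus its absolute value. Then $N^{-1}$ is entrywise nonnegative, with diagonal entries at least $1/2$ and row sums at most $1/\xi$. Use the solver to find $x$ such that all entries of $N^Tx$ lie in $[1/2,3/2]$. It follows that $1/4\le x_i\le3n/(2\xi)$. In $\diag(x)A_1$, the diagonal exceeds the sum of the other absolute values by at least $\xi/4$ in each row, and by at least $1/2$ in each column. The matrix $\frac{\xi}{6n}\diag(x)A_1$ is therefore normalized and $\mu$-dominant, with $\mu=\xi^2/(24n)$. The diagonal scaling is known, so its effect on the determinant and on the inverse can be undone.
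\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:expand}]
Build a matrix $A_0$ on $G'$ as follows. For each edge $ij$ of $G(A)$, choose an edge $uv$ with $u\in T_i$ and $v\in T_j$. Place $A_{ij}$ at $(u,v)$ and $A_{ji}$ at $(v,u)$, and add $|A_{ij}|$ and $|A_{ji}|$ to the diagonal at $u$ and $v$ respectively. Add $A_{ii}-\sum_{j\ne i}|A_{ij}|$ to the diagonal at a chosen root of $T_i$. Let $A'=A_0+\Lambda L$, where $L$ is the Laplacian of the forest $\bigcup_iT_i$. This matrix is DD.

Describe a vector by its values at the roots and its differences along the edges of the forest. The matrix $J$ that recovers the vector from these coordinates has entries $0$ and $1$ and determinant $\pm1$. Its first $n$ columns are the indicators of the trees. Hence
\[
J^TA'J=\begin{pmatrix}A&A_{12}\\ A_{21}&\Lambda I+A_{22}\end{pmatrix},
\]
where $A_{12}$, $A_{21}$ and $A_{22}$ do not depend on $\Lambda$ and have norm $(2n')^{O(1)}$. Eliminate the lower block. With $\zeta=(2n'\kappa)^{O(1)}/\Lambda$, the log-determinant of $J^TA'J$ is within $\zeta$ of $\log\det A+(n'-n)\log\Lambda$, and its inverse is within $\zeta$ of $\diag(A^{-1},0)$. Since $A'^{-1}=J(J^TA'J)^{-1}J^T$, all the claims follow for a large enough $c$.
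\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Put $a=1/\log_2(2n)\le1/2$, so that $t^a\le2$. Choose a non-empty subgraph, with $v$ vertices and $e$ edges, that maximizes $\beta=e/v^{1+a}$. Then $\beta\ge D_0/2$. We work inside this subgraph. Comparing it with the result of deleting one vertex shows that every degree is at least $\beta(v^{1+a}-(v-1)^{1+a})\ge D_0/2$.

Let $Y$ be a set of at most $v/2$ vertices, and let $Y^+$ be $Y$ together with its neighbors. Every edge lies inside $Y^+$ or avoids $Y$. Maximality gives
\[
v^{1+a}\le|Y^+|^{1+a}+(v-|Y|)\,v^a.
\]
Thus $|Y^+|^{1+a}\ge|Y|v^a\ge2^a|Y|^{1+a}$, and $|Y^+|\ge(1+0.4a)|Y|$.

Let $L=2+2\lceil\log n/\log(1+0.2a)\rceil$, $L_0=h^2L$ and $D_0=12L_0/a$. Choose any $h$ vertices. We join their pairs one at a time by internally disjoint paths of length at most $L$. For the current pair, remove the other chosen vertices and the interiors of the earlier paths. At most $L_0$ vertices are removed. In what remains, the ball of radius $1$ around either endpoint has at least $D_0/2-L_0\ge5L_0/a$ vertices. While a ball $Y$ has at most $v/2$ vertices, the next ball has at least $(1+0.4a)|Y|-L_0\ge(1+0.2a)|Y|$ vertices. Both balls of radius $L/2$ therefore have more than $v/2$ vertices, and they meet.
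\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:front}]
\emph{Signs.} We use Gremban's doubling \cite{Gre}. Write a matrix as $N=N_0+N_+$, where $N_+$ holds its positive off-diagonal entries, and put
\[
N^{\sharp}=\begin{pmatrix}N_0&-N_+\\-N_+&N_0\end{pmatrix},
\qquad J=\frac1{\sqrt2}\begin{pmatrix}I\\-I\end{pmatrix}.
\]
Then $J^TN^\sharp=NJ^T$ and $J^TJ=I$. The matrix $N^\sharp$ has no positive off-diagonal entry, and it is $\mu$-dominant if $N$ is. The solver therefore applies to $\mu$-dominant matrices of any sign pattern.

\emph{The preconditioner.} Write $\|x\|_M^2=x^TMx$. Let $N$ be $M-\frac\mu2I$ with every off-diagonal entry smaller than $\mu/(8s)$ in absolute value set to zero. The removed entries form a matrix of norm at most $\mu/8$. So $N$ is $(\mu/2)$-dominant and $x^TNx\le\|x\|_M^2$.

Add one row and one column to $N^\sharp$ to obtain an Eulerian Laplacian. Its weights lie between $\mu/(8s)$ and $2$. Sparsify it, delete the added row and column, and call the result $K_0$. Both $K_0$ and its transpose are DD, and the triangle inequality gives the same for $J^TK_0J$. The matrix $K=J^TK_0J+\frac\mu2I$ is thus $(\mu/2)$-dominant. It has $\Ot(s)$ non-zero entries, and
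\begin{equation}\label{eq:precond}
|x^T(M-K)y|\le\tfrac18\|x\|_M\|y\|_M+\tfrac\mu8\|x\|\|y\|\le\tfrac14\|x\|_M\|y\|_M.
\end{equation}

\emph{Solves.} The iteration $x\leftarrow x+K^{-1}(b-Mx)$ turns an error $e$ into $e'=K^{-1}(K-M)e$. By \eqref{eq:precond},
\[
\tfrac34\|e'\|_M^2\le e'^TKe'=e'^T(K-M)e\le\tfrac14\|e'\|_M\|e\|_M.
\]
So the error is multiplied by at most $1/3$. Both $M$ and $K$ have norm $O(1)$ and symmetric part at least $\frac\mu2I$. Applying $K^{-1}$ by the solver, with relative residual a fixed power of $\mu/2$, keeps this factor below $1/2$. Hence $O(\log(1/(\mu\nu)))$ iterations suffice, each of cost $\Ot(\tau)$. Inequality \eqref{eq:precond} persists for $M+tI$ and $K+tI$ with $t\ge0$, and the conditioning bounds only improve. So we can solve systems in $M+tI$ at the same cost.

\emph{The determinant.} Let $M_j=M+(2^j-1)\mu I$ and $N_j=2^j\mu M_{j+1}^{-1}$. Then $\|N_j\|\le1/2$ and $M_j=M_{j+1}(I-N_j)$. For every $p\ge1$,
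\[
\log\det M=\log\det M_p-\sum_{j=0}^{p-1}\sum_{r\ge1}\frac{\Tr(N_j^r)}r.
\]
For a suitable $p=O(\log(s/(\mu\nu)))$, the first term is within $\nu/3$ of $s\log((2^p-1)\mu)$. Truncating each series after $O(\log(sp/\nu))$ terms loses at most another $\nu/3$ in total. Compute the remaining traces by applying $N_j$ repeatedly to each of the $s$ basis vectors. Since $N_j$ is a contraction, an error $(\nu/(sp))^{O(1)}$ per application keeps the total error below $\nu$. This takes $\Ot(s)$ solves.
\end{proof}

\end{document}
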